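\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cpone}{\C\textup{P}^1}
\newcommand{\cptwo}{\C\textup{P}^2}
\renewcommand{\d}{\partial}
\newcommand{\db}{\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Sandwiched singularities with infinitely many Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Plamenevskaya and Starkston described the minimal symplectic fillings of the link of a sandwiched singularity by immersed disk arrangements, and found links with arbitrarily many fillings that are not Milnor fibers. We show that a single link can have infinitely many such fillings, with distinct fundamental groups, and that its resolution graph can contain any given sandwiched graph. For rational singularities with reduced fundamental cycle, we find the exact multiplicity at which finiteness fails. In multiplicity at most five there are finitely many minimal fillings up to symplectic deformation, and all of them are Milnor fibers. In each multiplicity at least six, some link has infinitely many simply connected Stein fillings that are homeomorphic but not deformation equivalent.
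\end{abstract}

\maketitle

\section{Introduction}

This paper asks how far the symplectic fillings of a rational surface singularity can be from its smoothings. Let $(X,0)$ be a normal surface singularity, and let $(Y,\xi)$ be its link with the canonical contact structure. The contact link depends only on the resolution graph, so the Milnor fibers of all singularities with this graph are Stein fillings of $(Y,\xi)$. We call a filling \emph{unexpected} if it is not homeomorphic to any of them. Links of quotient singularities have finitely many minimal fillings, none of them unexpected \cite{Lis,NPP,PPSU}. Links of non-rational singularities can have infinitely many \cite{AO}.

Sandwiched singularities lie between these extremes. De Jong and van Straten \cite{dJvS} obtained their Milnor fibers from \emph{picture deformations} of a decorated plane curve germ. Plamenevskaya and Starkston proved that all minimal fillings are obtained in the same way from more general objects, called \emph{DJVS arrangements}. They did this first for rational singularities with reduced fundamental cycle \cite{PS1}, and then for all sandwiched singularities \cite[Theorem 1.1]{PS2}. The open books used in their proof exist only for sandwiched singularities \cite{BP}. They also showed that for each sandwiched graph $G$ and each $N$, some sandwiched graph containing $G$ has at least $N$ unexpected fillings \cite[Theorem 1.2]{PS2}; see \cite{BPS} for examples that are rational homology disks.

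These results leave open whether a fixed link has finitely many fillings. The graph in \cite[Theorem 1.2]{PS2} grows with $N$, and the fillings are distinguished by incidence matrices, of which a fixed link has only finitely many. Finiteness had been conjectured for all planar contact manifolds \cite{LW}, a class that includes the links with reduced fundamental cycle. Baykur \cite{Ba} recently disproved this conjecture. His fillings have $b_1>0$, so their boundaries are not links of rational singularities. Ozbagci \cite{Oz} then gave counterexamples that are rational homology spheres. To our knowledge, no link of a rational singularity was known to have infinitely many minimal fillings.

Our first theorem determines the multiplicities in which picture deformations suffice in the description of \cite{PS1,PS2}. Two fillings are \emph{deformation equivalent} if, after a diffeomorphism, their symplectic forms are joined by a path of strong fillings. We put no condition on the diffeomorphism along the boundary.

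\begin{theorem}\label{thm:threshold}
Consider rational singularities with reduced fundamental cycle and multiplicity~$m$.

(1) If $m\le5$, the contact link has finitely many minimal symplectic fillings up to deformation equivalence. Each of them is given by a picture deformation, and so is deformation equivalent to a Milnor fiber of a singularity with the same graph.

(2) For every $m\ge6$, there is such a singularity whose contact link has infinitely many simply connected Stein fillings that are all homeomorphic. No two of them are deformation equivalent, and none is deformation equivalent to a Milnor fiber.
\end{theorem}

For $m=6$, the graph in (2) is star-shaped, with a central vertex $-6$ and six legs of four $(-2)$ vertices each. Some cases of (1) were known: besides the quotient singularities, they include the case where the germ is a pencil of lines \cite[Section 1]{PS1} and certain Seifert fibered links \cite{CP}. Part (1) allows arbitrary tangencies between the branches of the germ.

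Our second theorem replaces the number $N$ in \cite[Theorem 1.2]{PS2} by infinity.

\begin{theorem}\label{thm:infinite}
Every sandwiched graph $G$ is a plumbing subgraph of a sandwiched graph $K$ whose contact link has infinitely many unexpected Stein fillings with pairwise non-isomorphic fundamental groups. Links with this property occur for rational singularities with reduced fundamental cycle in every multiplicity $m\ge8$.
\end{theorem}

For $m=8$, the graph has a central vertex $-8$ and eight legs of three $(-2)$ vertices each. The threshold in Theorem~\ref{thm:threshold} is sharp for deformation equivalence. We do not know whether infinitely many homeomorphism types can occur in multiplicity $6$ or $7$, or whether the fillings in Theorem~\ref{thm:threshold}(2) are diffeomorphic.

The infinite families are twisted fiber sums of genus zero fibrations built from a pencil of conics. Using twisted fiber sums to create torsion of growing order is an idea of Ozbagci and Stipsicz \cite{OS}. Related twistings appear in \cite{ADK,Ba}, and relations coming from line arrangements appear in \cite{Hi,Ba}. In our setting the monodromy must be a product of positive twists about disjoint curves, and the torsion appears only in a finite cover. The finiteness proof uses Gromov's pencils of pseudoholomorphic curves \cite{Gr}, in an elementary form close to that of Chirka \cite{Ch}.

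Section~\ref{sec:setup} recalls the arrangements and shows that a sandwiched graph has finitely many Milnor fibers. Section~\ref{sec:small} proves Theorem~\ref{thm:threshold}(1). Section~\ref{sec:conics} constructs the infinite families. Section~\ref{sec:distinguish} distinguishes their members and completes both proofs.

\section{Decorated germs, disk arrangements, and Milnor fibers}\label{sec:setup}

\subsection{DJVS arrangements}
A sandwiched graph, together with an augmentation by $(-1)$ vertices, determines the topological type of a \emph{decorated germ} $(C,w)$. This is a plane curve germ with a weight $w_i$ on each branch $C_i$. Every singularity with the given graph is encoded by a decorated germ of this type \cite[Remark 2.9]{PS2}. We choose coordinates $(x,y)$ in which no branch has a vertical tangent, and we work over a closed disk $\D$ in the $x$-line.

A \emph{DJVS arrangement} is a union $\Gamma$ of immersed disks $\Gamma_i\subset\D\times\C$, each a simple branched cover of $\D$, with finitely many marked points. All intersections and self-intersections are marked and are modeled on complex lines. The remaining marked points are called \emph{free}. Marked points and branch points lie in distinct fibers over the interior of $\D$. The arrangement is \emph{compatible} with $(C,w)$ if $\d\Gamma_i=\d C_i$ and the multiplicities of the marked points on $\Gamma_i$ add up to $w_i$. A \emph{picture deformation} is a $\delta$-constant holomorphic deformation of the decorated germ whose nearby members are compatible arrangements, in generic coordinates.

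Blow up a bidisk containing $\Gamma$ at the marked points, and remove a neighborhood of the strict transforms of the $\Gamma_i$. Call the result $W_\Gamma$.

\begin{theorem}[{\cite{dJvS}, \cite[Theorem 2.8]{PS2}}]\label{thm:known}
Let $(X,0)$ be a sandwiched singularity with decorated germ $(C,w)$. Its Milnor fibers are the manifolds $W_\Gamma$ given by picture deformations of $(C,w)$. For every compatible arrangement $\Gamma$, the manifold $W_\Gamma$ is a Stein filling of the contact link, and every minimal filling is deformation equivalent to one of these.
\end{theorem}

\subsection{Reduced fundamental cycle}\label{ss:reduced}
The fundamental cycle is reduced when every vertex $v$ has valency $a(v)\le-v\cdot v$. The multiplicity is then $m=\sum_v(-v\cdot v-a(v))$. We use the following facts from \cite{PS1}.

Take a sphere with $-v\cdot v$ holes for each vertex, and glue these spheres along one circle for each edge. The result is a planar surface $P$ with $m$ boundary components. The contact link has an open book with page $P$, whose monodromy is the product of the positive Dehn twists about the gluing circles and the boundary components. We call all of these the \emph{twisting curves}. Positive factorizations of the monodromy give Stein fillings, and by Wendl's theorem \cite{We1} they give all minimal fillings up to deformation.

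Declare any one boundary component to be the outer one, and call the others holes. This choice gives a decorated germ with one smooth branch for each hole. The intersection number $C_i\cdot C_j$ counts the twisting curves that enclose both holes $i$ and $j$, and $w_i$ counts those that enclose hole $i$. Every positive factorization comes from a compatible arrangement of graphs of functions $\D\to\C$, which can be taken holomorphic near the intersection points. A marked point lies on $\Gamma_i$ exactly when its vanishing cycle encloses hole $i$. For a picture deformation, the resulting Lefschetz fibration is compatible with the Stein structure of the Milnor fiber \cite[Theorem 1.4]{PS1}.

An \emph{isotopy} of arrangements of graphs is a smooth family in which the graphs stay pairwise transverse and disjoint over $\d\D$, and intersection points neither merge nor split. An isotopy preserves the braid monodromy up to Hurwitz moves and conjugation. The weights determine the number of free points. Hence isotopic arrangements with the same weights give deformation equivalent fillings.

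\subsection{Finiteness of Milnor fibers}
A graph usually supports infinitely many analytic types, so the next statement needs an argument.

\begin{prop}\label{prop:milnor}
The Milnor fibers of all singularities with a given sandwiched graph have finitely many diffeomorphism types. If the fundamental cycle is reduced, they lie in finitely many deformation classes.
\end{prop}

\begin{proof}
Fix an augmentation. The braid monodromy and the weights of an arrangement $\Gamma$ determine the (nearly) Lefschetz fibration on $W_\Gamma$ \cite[Section 4]{PS2}. So it suffices to show that picture deformations have finitely many braid monodromies, up to Hurwitz moves and conjugation.

Write a picture deformation with parameter $s$ as $f=y^d+a_1(x,s)y^{d-1}+\dots+a_d(x,s)=0$, where $d$ is the multiplicity of $C$. The discriminant of $f$ in $y$ is a unit times a Weierstrass polynomial $\Delta(x,s)$ in $x$. The degree of $\Delta$ is $e=\mu(C)+d-1$, which depends only on the topological type of $C$. By Weierstrass division, $a_i=r_i+\Delta^2h_i$, where $r_i$ is a polynomial in $x$ of degree less than $2e$.

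For $t\in[0,1]$, let $f_t$ have coefficients $a_i-t\Delta^2h_i$. Its discriminant is congruent to that of $f$ modulo $\Delta^2$. It is therefore a unit times $\Delta$, on a neighborhood of the origin independent of $t$. So for small $s$, the curves $f=0$ and $f_1=0$ have the same braid monodromy over a small disk, which we rescale to the unit disk.

Consider the polynomials that are monic of degree $d$ in $y$ and have degree less than $2e$ in $x$. For $j\le e$, take those whose discriminant has no zeros on the unit circle and exactly $j$ distinct zeros inside it. They form a semialgebraic set, which has finitely many path components. Along a path in this set the zeros never collide, so the braid monodromy is constant up to Hurwitz moves and conjugation. The polynomial $f_1$ lies in one of these sets.
\end{proof}

\section{Singularities of multiplicity at most five}\label{sec:small}

We will show that a graph passing through few multiple points of the other graphs can be made nearly vertical. Throughout this section, $\D$ is the unit disk.

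\subsection{Nearly vertical graphs}
Let $\Gamma'$ be an arrangement of at most three graphs, of functions $f_j$. Its multiple points lie in distinct fibers, since any two of them share a graph. Fix $\kappa\ge1$ and a set $\sigma$ of at most $\kappa$ multiple points. Complete $\sigma$ to a set of $\kappa$ points $(x_i,y_i)$, with distinct $x_i$ in the interior of $\D$, by adding auxiliary points in fibers that contain no multiple point. Put $Q=\prod(x-x_i)$, and let $L$ be the polynomial of degree less than $\kappa$ with $L(x_i)=y_i$.

For large $|c|$, the function $(L+cQ-f_j)/c$ is $C^1$-close to $Q$. So the graph of $L+cQ$ meets each graph of $\Gamma'$ transversely in $\kappa$ points, one near each fiber $x=x_i$. The multiple points of $\Gamma'$ that it contains are exactly those in $\sigma$. Let $\Gamma'*\sigma$ denote the union of $\Gamma'$ with this graph. These estimates are uniform in compact families, and the space of choices of auxiliary points is connected. Hence the isotopy class of $\Gamma'*\sigma$ depends only on $\kappa$ and the isotopy class of the pair $(\Gamma',\sigma)$.

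\begin{lemma}\label{lem:vertical}
Let $\Gamma$ be the union of $\Gamma'$ and the graph of a function $g$, with all functions holomorphic near the intersection points. Suppose that $g=x^\kappa$ and $|f_j|\le1/2$ on $\d\D$. Suppose also that the set $\sigma$ of multiple points of $\Gamma'$ on the graph of $g$ has at most $\kappa$ elements. Then $\Gamma$ is isotopic to $\Gamma'*\sigma$.
\end{lemma}

\begin{proof}
Choose the auxiliary points on the graph of $g$. After an isotopy near $\d\D$, extend the functions smoothly to $\C$ by $g(x)=x^\kappa$ and $f_j(x)=f_j(x/|x|)$ for $|x|\ge1$. There is a smooth function $A(x,y)$ such that $g$ and all the $f_j$ solve $\db u=A(x,u)$. Indeed, we can take $A=0$ near the intersection points, and elsewhere the graphs are disjoint. We can arrange that $A$ is supported in a region where $|y|$ is bounded, that $A=0$ when $|x|\ge1$ and $|y|\ge3/4$, and that $|A|\le\mathrm{const}/(1+|x|)$.

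For $R>1$, let $A_R$ be the product of $A$ with a cutoff function of $|x|$ that equals $1$ on $[0,R]$ and vanishes beyond $2R$. For $c\in\C$, consider the following problem on $\C$:
\begin{equation}\label{eq:pencil}
\db u=A_R(x,u),\qquad u(x_i)=y_i,\qquad u=cx^\kappa+O(|x|^{\kappa-1})\ \text{ at infinity}.
\end{equation}
The function $g$ solves it for $c=1$.

\emph{Step 1: the solutions form a pencil.}
For a bounded function $\phi$ with compact support, let $T\phi$ be its Cauchy transform minus the polynomial of degree less than $\kappa$ that interpolates this transform at the $x_i$. The Cauchy transform is H\"older of exponent $1/2$, with constant bounded by a multiple of $\|\phi\|_{L^4}$. Therefore
\begin{equation}\label{eq:growth}
|T\phi(x)|\le\mathrm{const}\,\|\phi\|_{L^4}(1+|x|)^{\kappa-1/2}.
\end{equation}
Problem \eqref{eq:pencil} is equivalent to $u=L+cQ+v$ with $v=T(A_R(\cdot,u))$. The operator $T$ is compact on continuous functions on the disk of radius $2R$, and $A_R$ is bounded. So a solution exists by Schauder's fixed point theorem.

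Let $\eta$ be the difference of two solutions, with parameters $c$ and $c'$. Then $|\db\eta|\le a|\eta|$ for a bounded function $a$ with compact support. By the similarity principle, $\eta=e^\psi h$, where $h$ is entire and $\psi$ is continuous and vanishes at infinity. The growth of $\eta$ and its $\kappa$ prescribed zeros force
\begin{equation}\label{eq:difference}
\eta=(c-c')e^\psi Q.
\end{equation}
In particular, the solution $u_c$ is unique. The same argument applies to the linearized equation. So the linearization, which is the identity minus a compact operator, is invertible, and $u_c$ depends smoothly on $c$. By \eqref{eq:difference} and its linearized version, $c\mapsto u_c(x)$ is an injective local diffeomorphism for $x\ne x_1,\dots,x_\kappa$, and $c\mapsto du_c(x_i)$ is injective.

The $L^4$ norm of $A_R(\cdot,u)$ is bounded independently of $R$ and $u$. By \eqref{eq:growth}, we can fix $R$ so large that $|u_c|>1$ on the circle $|x|=R$ whenever $|c|>1/2$. From now on we work over the disk $|x|\le R$, where $A_R=A$. Enlarging the disk in this way does not change the isotopy classes in the statement.

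\emph{Step 2: only countably many members are degenerate.}
Call $c$, with $|c|>1/2$, \emph{bad} if the graph of $u_c$ is tangent to a graph of $\Gamma'$ or contains a multiple point of $\Gamma'$ outside $\sigma$. By Step 1, only finitely many members contain such a multiple point or have a tangency over some $x_i$.

Suppose that $u_{c_0}$ is tangent to $f_j$ at some other point $x_0$. Near $x_0$ we can write $f_j(x)=u_{h(x)}(x)$ with $h$ smooth and $h(x_0)=c_0$. The nearby tangencies are the critical points of $h$. Since $f_j$ and the $u_c$ solve the same equation, $\d_cu\circ dh$ is complex linear. Thus $h$ satisfies a linear Cauchy--Riemann equation for a complex structure on the target that depends on $x$. After differentiating this equation, the similarity principle shows that the critical points of $h$ are isolated unless $h$ is constant \cite[Sections 2.3 and 2.4]{MS}. If $h$ were constant, unique continuation would give $f_j=u_{c_0}$, which is false on $|x|=R$. So there are only countably many bad values.

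We can therefore join $1$ to arbitrarily large values of $c$ by a path in $\{|c|>1/2\}$ that avoids the bad values. This gives an isotopy from $\Gamma$ to the union of $\Gamma'$ and the graph of $u_c$.

\emph{Step 3: large $c$.}
Write $u_c=L+cQ+v_c$. The functions $v_c$ are bounded in $C^{1/2}$ on the disk of radius $2R$. Since $A_R$ is bounded and Lipschitz, $A_R(\cdot,u_c)$ has $C^{1/2}$ norm $O(|c|^{1/2})$. Schauder estimates then give $\|v_c\|_{C^1}=O(|c|^{1/2})$. Hence $(L+cQ+tv_c-f_j)/c$ tends to $Q$ in $C^1$, uniformly for $t\in[0,1]$. Since $v_c(x_i)=0$, for large $c$ the graphs of $L+cQ+tv_c$ give an isotopy to $\Gamma'*\sigma$.
\end{proof}

\subsection{All fillings come from picture deformations}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(1)]
We first treat $m=5$. Fix a positive factorization of the monodromy.

\emph{Choosing the outer component.}
The twisting curves are disjoint. So we can label the boundary components $\d_0,\dots,\d_4$ so that the twisting curves not parallel to the boundary are $k\ge0$ curves cutting off $\d_0,\d_1$ and $l\ge0$ curves cutting off $\d_3,\d_4$. Let $n_{ij}$ be the number of vanishing cycles that separate $\d_i,\d_j$ from the other three components. Exchanging the names of $\d_0$ and $\d_1$ if necessary, we may assume that
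\[
n_{02}\le n_{12}.
\]
Take $\d_0$ as the outer component, and let $\kappa\ge1$ be the number of twisting curves parallel to it. Then
\[
C_1\cdot C_j=\kappa\quad(j=2,3,4),\qquad C_2\cdot C_3=C_2\cdot C_4=\kappa+k,\qquad C_3\cdot C_4=\kappa+k+l.
\]
The factorization comes from an arrangement $\Gamma=\Gamma_1\cup\dots\cup\Gamma_4$, and we may take its boundary values to be $x^\kappa$, $x^{\kappa+k}/2$, $x^{\kappa+k+l}/4$ and $0$.

Let $\Gamma'=\Gamma_2\cup\Gamma_3\cup\Gamma_4$, and let $\sigma$ be the set of its multiple points on $\Gamma_1$. Let $n_0$ be the number of vanishing cycles parallel to $\d_0$. Counting the points of $\Gamma_1\cap\Gamma_2$ and the points of $\sigma$ gives
\[
\kappa=n_{12}+n_{03}+n_{04}+n_0,\qquad |\sigma|=n_{02}+n_{03}+n_{04}+n_0\le\kappa.
\]
By Lemma~\ref{lem:vertical}, $\Gamma$ is isotopic to $\Gamma'*\sigma$.

\emph{Finiteness.}
After rescaling $y$, the lemma also applies to $\Gamma_2$ inside $\Gamma'$, because $\Gamma_2$ contains at most $\Gamma_2\cdot\Gamma_3=\kappa+k$ points of $\Gamma_3\cap\Gamma_4$. It also applies to $\Gamma_3$ inside $\Gamma_3\cup\Gamma_4$. Move $\Gamma_4$ to $y=0$ and take the auxiliary points on it. We find that $\Gamma'$ is isotopic, for all small $\lambda\ne0$, to the arrangement $\Gamma'(\lambda)$ formed by the graphs of
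\[
Q_2,\qquad\lambda Q_3,\qquad0.
\]
Here $Q_2$ and $Q_3$ are monic polynomials of degrees $\kappa+k$ and $\kappa+k+l$, with simple roots in the interior of $\D$. Their common roots are the triple points. The number of common roots determines $\Gamma'$ up to isotopy, and there are then finitely many choices of $\sigma$. This proves finiteness.

\emph{A holomorphic family.}
The multiple points of $\Gamma'(\lambda)$ are the roots of $Q_2Q_3$ on the line $y=0$, together with one solution of $Q_2=\lambda Q_3$ near each root of $Q_2$ that is not a root of $Q_3$. All of them depend holomorphically on $\lambda$, including at $\lambda=0$. Complete $\sigma$ by fixed auxiliary points on $y=0$, and let $Q_\lambda$ and $L_\lambda$ be the polynomials used to define $\Gamma'(\lambda)*\sigma$.

Some interpolation points may collide at $\lambda=0$, but this happens only at roots of $Q_2$, and the colliding points lie on the graph of $Q_2$. Thus $L_\lambda$ is the remainder modulo $Q_\lambda$ of a fixed holomorphic function, equal to $Q_2$ near the roots of $Q_2$ and to $0$ near the other interpolation points. By Hermite's integral formula, $L_\lambda$ is holomorphic at $\lambda=0$.

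For $(\lambda,\mu)$ in a small bidisk, consider the functions
\[
g_1=Q_\lambda+\mu L_\lambda,\qquad g_2=\mu Q_2,\qquad g_3=\lambda\mu Q_3,\qquad g_4=0.
\]
If $\lambda\ne0$ and $\mu\ne0$ is small enough, their graphs form $\Gamma'(\lambda)*\sigma$ with $c=1/\mu$, up to rescaling $y$. On the whole bidisk, each $g_1-g_j$ has $\kappa$ zeros in $\D$ and none on $\d\D$. Let $\mathcal Z$ be the set of parameters where $\lambda\mu=0$, or some $g_1-g_j$ has a multiple zero in $\D$, or the graph of $g_1$ contains a multiple point of the other graphs outside $\sigma$. This is a proper analytic subset of the bidisk, so its complement is connected. Every parameter outside $\mathcal Z$ therefore gives an arrangement isotopic to $\Gamma$.

\emph{The picture deformation.}
Choose $(\lambda_0,\mu_0)\notin\mathcal Z$, and set $\lambda=\lambda_0s^l$ and $\mu=\mu_0s^k$ for $|s|\le1$. This holomorphic disk is not contained in $\mathcal Z$, so it avoids $\mathcal Z$ for small $s\ne0$. Define $C_i^s$ by $y=s^\kappa g_i(x/s)$. Since $\deg L_\lambda<\kappa$, these equations extend holomorphically to $s=0$, where they become
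\[
y=x^\kappa,\qquad y=\mu_0x^{\kappa+k},\qquad y=\lambda_0\mu_0x^{\kappa+k+l},\qquad y=0.
\]
This germ has the topological type of $C$. With the weights $w_i$, it defines a singularity with the given graph. The curves $C_i^s$ and $C_j^s$ have $C_i\cdot C_j$ intersection points over $|x|<|s|$, so they have no others near the origin. Mark the intersection points and add as many free points as $\Gamma$ has. We obtain a picture deformation isotopic to $\Gamma$, as required.

For $m\le4$, take $k=0$ and omit the first $5-m$ branches. Any choice of the outer component then works.
\end{proof}

\section{Pencils of conics and twisted fiber sums}\label{sec:conics}

\subsection{Blocks}
For integers $u_1,\dots,u_m\ge2$, let $Y(u_1,\dots,u_m)$ be the contact link of the star-shaped graph with central vertex $-m$ whose $i$-th leg consists of $u_i-1$ vertices $-2$. The fundamental cycle is reduced and the multiplicity is $m$. The monodromy in Section~\ref{ss:reduced} is $\prod t_{\d_i}^{u_i}$.

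\begin{definition}
A \emph{block} is a genus zero Lefschetz fibration $Z\to S^2$ with disjoint sections $S_1,\dots,S_m$ of self-intersections $-u_i\le-2$, such that every component of every singular fiber meets a section.
\end{definition}

Removing neighborhoods of the sections and of a regular fiber gives a Stein filling of $Y(u_1,\dots,u_m)$. Its vanishing cycles $v_j\subset P$ satisfy $\prod_jt_{v_j}=\prod_it_{\d_i}^{u_i}$, and every such factorization closes up to a block. The right side is central. So if $\tau$ is the Dehn twist about a curve $\gamma\subset P$, then for every $n$,
\begin{equation}\label{eq:double}
\prod_jt_{v_j}\cdot\prod_jt_{\tau^n(v_j)}=\prod_it_{\d_i}^{2u_i}.
\end{equation}
We call this factorization the $n$-th \emph{twisted double} of the block.

\subsection{Three blocks from a pencil of conics}
Let $z\colon\cptwo\dashrightarrow\cpone$ be the pencil of conics through four general points $b_1,\dots,b_4$. It has three singular members, over $z_1,z_2,z_3$. Each is a pair of lines, meeting at a point $d_j$. Let $q$ be a general point of the plane.

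\emph{Six sections.} Blow up $q$, the $b_i$ and the $d_j$. The lines through $q$ give a genus zero fibration $Z_6\to\cpone$. Each of the six lines in the singular conics contains three of the blown up points. So these lines become disjoint sections $S_1,\dots,S_6$ of self-intersection $-2$. The map $z$ is now a morphism, and we number the sections so that
\begin{equation}\label{eq:special}
z^*(z_j)=S_{2j-1}+S_{2j}+2A_j,
\end{equation}
where $A_j$ is the exceptional curve over $d_j$. In the fiber through $b_i$, each component meets three sections, one from each pair. In the fiber through $d_j$, the curve $A_j$ meets two sections and the other component meets four.

\emph{Eight sections.} Put $z_4=z(q)$. The conic over $z_4$ and the exceptional curve over $q$ give two more sections $S_7,S_8$ of $Z_6$. They have self-intersection $-1$, are disjoint from $S_1,\dots,S_6$, and meet each other once, transversely, in a regular fiber. Blow up this point, with exceptional curve $A_4$. We obtain a block $Z_8$ with eight sections of self-intersection $-2$, in which \eqref{eq:special} holds for $j=1,\dots,4$.

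\emph{Nine sections.} Instead, take a general value $z_4\ne z(q)$. The conic $\Sigma$ over $z_4$ is a bisection of $Z_6$ of self-intersection $0$, branched over two regular values. Pull back $Z_6$ by the double cover $\Sigma\to\cpone$. The preimage of $\Sigma$ is a pair of sections $S_7,S_8$ that meet transversely in two points. Blow up these two points. We obtain a block $Z_9$ in which $S_1,\dots,S_8$ have self-intersection $-4$. The exceptional curve over $q$ gives a ninth section $S_9$, of self-intersection $-2$. Equation \eqref{eq:special} holds for $j=1,\dots,4$, where each $A_j$ is now a union of two curves. On $S_9$, the map $z$ is constant and different from all the $z_j$.

\subsection{Crystallographic quotients}\label{ss:quotients}
Consider the groups
\[
O_2=\langle a_1,\dots,a_4\mid a_j^2,\ a_1a_2a_3a_4\rangle,\qquad
O_3=\langle a_1,a_2,a_3\mid a_j^3,\ a_1a_2a_3\rangle.
\]
The group $O_r$ acts on the plane as $\Lambda\rtimes\Z/r$, where $\Lambda\cong\Z^2$ is a lattice of translations and each $a_j$ is a rotation through $2\pi/r$. Put $r=2$ for $Z_8$ and $Z_9$, and $r=3$ for $Z_6$. Let $\pi=\pi_1(P)$. The map $z$ sends $P$ into the complement of the points $z_j$, and so induces a homomorphism $\rho\colon\pi\to O_r$. By \eqref{eq:special}, $\rho$ sends the meridians of $S_{2j-1}$ and $S_{2j}$ to conjugates of $a_j$. It kills the meridian of $S_9$.

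For $Z_8$ and $Z_9$, let $N\subset\pi$ be the normal closure of the vanishing cycles. The meridians of the components of $A_j$ map to conjugates of $a_j^2=1$. So $\rho$ extends over the complement of the sections, and $\rho(N)=1$.

For $Z_6$ we need a smaller open set.

\begin{definition}\label{def:circ}
Let $Z$ be a genus zero Lefschetz fibration over $S^2$ with disjoint sections $S_1,\dots,S_m$, where $m\ge6$. Let $Z^\circ$ be the complement of one regular fiber, of $S_1,\dots,S_6$, and of all components of singular fibers that meet at most two of $S_1,\dots,S_6$.
\end{definition}

At most one component is removed from each singular fiber. Hence the fundamental group of the six-punctured fiber surjects onto $\pi_1(Z^\circ)$. For $Z_6$, let $N\subset\pi$ be the kernel. The components removed from $Z_6$ are $A_1,A_2,A_3$. So $z$ maps $Z_6^\circ$ into the complement of $z_1,z_2,z_3$, and again $\rho(N)=1$.

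We now choose the curve $\gamma$. For $r=2$, let $v$ be a vanishing cycle that encloses the holes $S_1$ and $S_2$ only. For $r=3$, let $v$ be the vanishing cycle of the fiber through $b_1$. In both cases $v\in N$, and $v$ encloses $r$ holes. Identify $P$ with a standard holed disk, with standard generators $\alpha_1,\alpha_2,\dots$ of $\pi$, so that $v=\alpha_1\cdots\alpha_r$. For $r=2$, arrange that $\alpha_3$ is a meridian of $S_3$. For $r=3$, arrange that the holes of $\alpha_1,\alpha_2,\alpha_3,\alpha_4$ lie over $z_1,z_2,z_3,z_2$, respectively.

Let $\gamma$ be the standard curve representing $\alpha_2\cdots\alpha_{r+1}$. The twist $\tau$ about $\gamma$ conjugates $\alpha_2,\dots,\alpha_{r+1}$ by $\gamma$ and fixes the other generators. The element $\rho(\gamma)$ is a product of $r$ rotations through $2\pi/r$, so it is a translation. It is nonzero, because its image in the abelianization of $O_r$ is $a_1+a_2$ for $r=2$ and $2a_2+a_3$ for $r=3$. Let $\delta\ge1$ be its divisibility in $\Lambda$.

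For $n\ge1$, let $\rho_n\colon\pi\to O_r/n\Lambda$ be the reduction of $\rho$. It kills $\gamma^n$, so $\rho_n\circ\tau^n=\rho_n$. Consequently $\rho_n$ factors through
\[
G_n=\pi/\bigl(N\cdot\tau^n(N)\bigr).
\]

\subsection{Torsion in cyclic covers}
Let $H$ be a finitely generated group and let $\chi\colon H\to\Z/r$ be onto. A generator of $\Z/r$ acts on the abelianization of $\ker\chi$ by an automorphism $\zeta$. Let $M_\chi$ be the quotient of this abelianization by the image of $1+\zeta+\dots+\zeta^{r-1}$. Define $\theta_r(H)$ to be the largest order of a torsion element in any of the groups $M_\chi$, or $1$ if there is no such $\chi$. There are finitely many $\chi$, and each $M_\chi$ is finitely generated. So $\theta_r(H)$ is a finite invariant of $H$.

\begin{lemma}\label{lem:torsion}
Let $H$ be a finitely generated group. If $\rho_n$ factors as $G_n\to H\to O_r/n\Lambda$, then $\theta_r(H)\ge n/\delta$. In particular, $\theta_r(G_n)\ge n/\delta$.
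\end{lemma}

\begin{proof}
Let $\chi\colon H\to\Z/r$ be the rotation part. Then $\gamma\in\ker\chi$, and $\chi(\alpha_1)$ is a generator. Put $\beta=\alpha_2\cdots\alpha_r$. In $H$ we have
\[
1=v=\alpha_1\beta,\qquad1=\tau^n(v)=\alpha_1\gamma^n\beta\gamma^{-n}.
\]
Hence $\gamma^n$ commutes with $\alpha_1$. The class $n[\gamma]\in M_\chi$ is thus fixed by $\zeta$, which gives $rn[\gamma]=0$.

On the other hand, $1+\zeta+\dots+\zeta^{r-1}$ vanishes on $\Lambda$. So we have a homomorphism $M_\chi\to\Lambda/n\Lambda$ that sends $[\gamma]$ to the class of $\rho(\gamma)$. This class has order at least $n/\delta$.
\end{proof}

\section{Distinguishing the fillings}\label{sec:distinguish}

\subsection{Fundamental groups}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
By Proposition~\ref{prop:milnor}, the Milnor fibers for a given graph have finitely many fundamental groups. So in each case it suffices to find Stein fillings on whose fundamental groups $\theta_2$ is unbounded.

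The twisted doubles of $Z_8$ are Stein fillings of $Y(4,\dots,4)$, and those of $Z_9$ are Stein fillings of $Y(8,\dots,8,4)$. Their fundamental groups are the groups $G_n$. Lemma~\ref{lem:torsion} therefore settles the multiplicities $8$ and $9$.

Now let $G$ be a sandwiched graph, with decorated germ $C_G$, and let $\Gamma_G$ be any picture deformation of $C_G$. For the link $Y(8,\dots,8,4)$, take the boundary component of $S_9$ as the outer one. This gives a decorated germ $C_*$ with eight smooth branches. The twisted doubles of $Z_9$ give compatible arrangements $\Gamma^n$.

Blow up the origin of $\C^2$, and use the chart $(x,y')\mapsto(x,xy')$, in which the exceptional curve is $x=0$. Place $C_*$ and $C_G$ at two different points of this curve, and let $C_K$ be the image of their union in $\C^2$. Increase the weight of each branch by its multiplicity. The graph $K$ of this decorated germ is sandwiched. It consists of $G$, the graph of $Y(8,\dots,8,4)$, and a new vertex $-3$. The new vertex is joined to the first exceptional curve of $C_G$ and to the end of the short leg of the star.

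In the same chart, place $\Gamma^n$ and $\Gamma_G$ in $\D\times D'$ and $\D\times D''$, where $D'$ and $D''$ are disjoint disks. After a small isotopy, the marked points and branch points lie in distinct fibers, none of them over $x=0$, and all sheets are constant near $x=0$. Take the image of $\Gamma^n\cup\Gamma_G$ in $\D\times\C$, and mark the origin, where all the sheets meet as distinct lines. This is a DJVS arrangement compatible with $C_K$. By Theorem~\ref{thm:known}, it gives a Stein filling of the link of $K$.

The blow-up at the origin is the union of our chart and the strict transform of the vertical line. The meridian of this strict transform is the product of the loops $\d D'$ and $\d D''$. By van Kampen's theorem, the fundamental group of the filling is
\[
H_n=\bigl(G_n*\pi_1(W_{\Gamma_G})\bigr)\big/\langle\!\langle\,\d D'\cdot\d D''\,\rangle\!\rangle.
\]
The loop $\d D'$ is a meridian of $S_9$, up to orientation, so $\rho_n$ kills it. We can therefore extend $\rho_n$ to $H_n$ by making it trivial on the second factor. Lemma~\ref{lem:torsion} gives $\theta_2(H_n)\ge n/\delta$.

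Finally, for $m\ge10$, let $G$ be a single vertex of self-intersection $8-m$. Then $K$ has reduced fundamental cycle and multiplicity $m$.
\end{proof}

\subsection{An invariant of the symplectic structure}
The group $\pi_1(Z^\circ)$ of Definition~\ref{def:circ} depends on a fibration. We now show that the filling determines it up to finitely many possibilities. The main point is to control the identification of the boundary. Fix $Y=Y(u_1,\dots,u_m)$ with $m\ge6$, and let $\beta_1,\dots,\beta_m$ be the components of the binding.

Let $U$ be Eliashberg's symplectic cap for the open book \cite{El}. It is obtained by capping off the pages with disks and filling the resulting sphere bundle with $D^2\times S^2$. It is a regular neighborhood of a configuration $D=F\cup S_1\cup\dots\cup S_m$ of symplectic spheres. Here $F^2=0$ and $S_i^2=-u_i$, and the $S_i$ are disjoint and meet $F$ once, positively and transversely. Each $\beta_i$ bounds a disk in $U$ that meets $D$ once, on $S_i$.

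Given a strong filling $W$ and a coorientation-preserving contactomorphism $\iota\colon\d W\to Y$, we can glue in $U$, after rescaling and inserting a piece of the symplectization. We obtain a closed symplectic manifold $X(W,\iota)$ containing $D$, well defined up to deformation.

Choose a tame almost complex structure $J$ for which $D$ is holomorphic and which is otherwise generic. By McDuff's theorem (see \cite{McD} and \cite[Theorem F]{We2}), the $J$-curves in the class $[F]$ are the fibers of a Lefschetz fibration. Its singular fibers are pairs of exceptional spheres, and it changes by an isotopy in generic one-parameter families of symplectic forms and almost complex structures. The constraint on $J$ does not affect this, since no $S_i$ is a component of a fiber. The $S_i$ are sections, and we define
\[
H(W,\iota)=\pi_1\bigl(X(W,\iota)^\circ\bigr).
\]
This group is invariant under deformations of the pair $(W,\iota)$. If $W$ comes from a block $Z$, with the tautological $\iota$, then $X(W,\iota)=Z$ with its given fibration, so $H(W,\iota)=\pi_1(Z^\circ)$.

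\begin{prop}\label{prop:invariant}
For a fixed filling $W$, the groups $H(W,\iota)$ lie in finitely many isomorphism classes.
\end{prop}

\begin{proof}
The manifold $Y$ is Seifert fibered over the sphere, and the $\beta_i$ are its singular fibers. Every diffeomorphism of $Y$ is isotopic to one that preserves the fibration \cite{Wa}. So the contactomorphisms that preserve the isotopy class of the ordered, oriented binding form a subgroup of finite index. It suffices to show that $H(W,h\iota)\cong H(W,\iota)$ for $h$ in this subgroup. We first compare the two gluings for the resolution, and then substitute $W$.

\emph{Step 1: capping the resolution.}
Let $E$ be a configuration of symplectic spheres with the graph of $Y$. By \cite{GS,GM}, it has a convex neighborhood $\mathcal N$ with contact boundary $Y$ and the following properties. There are arbitrarily small neighborhoods $\mathcal N_\epsilon$ of $E$ such that $\mathcal N\setminus\mathcal N_\epsilon$ is a piece of the symplectization. Moreover, $\mathcal N$ has a Lefschetz fibration that induces our open book and has one singular fiber. This fiber consists of $E$ and of disks, bounded by the $\beta_i$, that meet the last spheres of the legs.

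Let $M_h=\mathcal N\cup_hU$, using the same scale of $U$ for $h$ and for the identity. Since $h$ preserves the binding up to isotopy, the disks on the two sides combine to smooth spheres $e_1,\dots,e_m$ in $M_h$. The sphere $e_i$ meets $D\cup E$ once on $S_i$ and once on the last sphere of the $i$-th leg.

Since $Y$ is a rational homology sphere, the components of $D\cup E$ form a basis of $H_2(M_h;\Q)$. In this basis, the intersection form, the symplectic class, the canonical class $K_M$ and the classes $[e_i]$ are the same for $M_h$ and $M_{\mathrm{id}}$. In $M_{\mathrm{id}}$, the union $E\cup\bigcup e_i$ is the singular fiber. Therefore in both manifolds
\[
e_i^2=K_M\cdot e_i=-1,\qquad e_i\cdot e_j=0\quad(i\ne j),\qquad[E]+\sum_i[e_i]=[F].
\]

\emph{Step 2: the spheres $e_i$ can be made symplectic.}
By \cite{LL}, a smoothly embedded sphere with $e^2=K_M\cdot e=-1$ is homologous to a symplectic exceptional sphere. So $[e_i]$ has a stable $J$-holomorphic representative for every tame $J$. Take $J$ for which $D\cup E$ is holomorphic.

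Every $J$-curve meets $F$ nonnegatively, so all components of the representative are orthogonal to $F$. In particular, none of them is an $S_j$. Hence exactly one component $e$ meets $S_i$, and no component meets any other $S_j$. The remaining components are orthogonal to $D$, so their classes lie in the span of $E$. Such a component must be contained in $E$. Otherwise it would meet all spheres of $E$ nonnegatively, and by negative definiteness it would be a nonpositive combination of them, with nonpositive area.

Thus $[e]=[e_i]-B$, where $B\ge0$ is supported on $E$. The adjunction inequality gives
\[
0\le e^2+K_M\cdot e+2=B^2-2B\cdot e_i-K_M\cdot B.
\]
We have $B\cdot e_i\ge0$, and $K_M\cdot B\ge0$ because $E$ has no $(-1)$ spheres. Hence $B^2\ge0$, so $B=0$ and $e$ is an embedded sphere. We use it as $e_i$ from now on, and put $\Phi=E\cup\bigcup e_i$.

\emph{Step 3: a common neighborhood of $\Phi$.}
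After symplectic isotopies, the spheres $e_i$ for $M_h$ and for $M_{\mathrm{id}}$ agree near $E$ and meet $E$ and the $S_i$ orthogonally. They have equal areas and equal self-intersections. The symplectic neighborhood theorem then identifies neighborhoods of $\Phi$ in the two manifolds, by a symplectomorphism that is the identity near $E$ and matches the $S_i$. Choose tame almost complex structures that agree on these neighborhoods and make $D\cup\Phi$ holomorphic.

In either manifold, a stable curve in the class $[F]$ passes through each point outside $\Phi$. The component through this point is orthogonal to $[F]=[\Phi]$, so it is disjoint from $\Phi$. The components of $\Phi$ span the orthogonal complement of $[F]$. So the class of this component is a multiple of $[F]$, and pairing with $S_1$ shows that it is an integer multiple. By area it is the whole curve, and by adjunction it is embedded. Thus the complement of $\Phi$ is a sphere bundle over $S_1\setminus\Phi$. By Gromov compactness, its fibers converge to $\Phi$ at the puncture. We can therefore choose a neighborhood $V$ of $\Phi$, common to both manifolds, whose complement in each of them is a sphere bundle over a disk.

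\emph{Step 4: substituting $W$.}
Choose $\mathcal N_\epsilon$ in the interior of $V$, inside the region where the identification is the identity. Replace it by a rescaled copy of $W$, glued by $\iota$. Up to deformation, $M_{\mathrm{id}}$ becomes $X(W,\iota)$ and $M_h$ becomes $X(W,h\iota)$. Both manifolds contain the same modification $V_W$ of $V$.

Use the same generic $J$ on the two copies of $V_W$, keeping it unchanged near $\d V$ and outside $V$. The spheres outside $V$ are still fibers. By positivity of intersections, all other fibers lie in $V_W$, and these are the same in both manifolds. So both open sets $X^\circ$ are obtained from the same subset of $V_W$ by attaching a collar. Their fundamental groups are isomorphic.
\end{proof}

\subsection{Simply connected fillings}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(2)]
Add $m-6$ general lines to the construction of $Z_6$, and blow up all the new double points. This gives a block with $m$ sections, where $u_i=m-4$ for $i\le6$ and $u_i=m-2$ for $i>6$. Lift the curve $\gamma$ of Section~\ref{ss:quotients} to the $m$-holed sphere in any way. Take the $n$-th twisted double \eqref{eq:double}, and append one twist about each boundary component. Let $W_n$ be the resulting Stein filling of $Y=Y(2u_1+1,\dots,2u_m+1)$, and let $\iota_n$ be the tautological identification of its boundary. The appended vanishing cycles kill $\pi_1(P)$, so $W_n$ is simply connected.

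We compute $H(W_n,\iota_n)$. Each singular fiber that comes from a new double point or an appended twist has a component that meets at most one of $S_1,\dots,S_6$. Removing this component amounts to blowing it down and removing a point. So these fibers do not affect the group. What remains is two copies of $Z_6^\circ$, glued along a fiber by $\tau^n$. Hence $H(W_n,\iota_n)=G_n$, and Lemma~\ref{lem:torsion} gives
\[
\theta_3\bigl(H(W_n,\iota_n)\bigr)\ge n/\delta.
\]

By Gray's theorem and Proposition~\ref{prop:invariant}, the groups $H(W,\iota)$ take finitely many values as $W$ ranges over a deformation class. So each deformation class contains only finitely many of the $W_n$. By Proposition~\ref{prop:milnor}, only finitely many classes contain a Milnor fiber. We can thus pass to an infinite subsequence of pairwise inequivalent fillings, none of which is equivalent to a Milnor fiber.

The intersection forms of the $W_n$ are negative definite, since $W_n$ lies in the complement of a fiber in a blown up ruled surface. They all have the same rank and have determinant $\pm|H_1(Y)|$, so they lie in finitely many isomorphism classes. By Boyer's theorem \cite{Bo}, the compact simply connected $4$-manifolds with a given boundary and a given intersection form have finitely many homeomorphism types. A further infinite subsequence therefore consists of homeomorphic manifolds.
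\end{proof}

\end{document}
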